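\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\sdp}{\mathrm{sdp}}
\newcommand{\Gap}{\mathrm{Gap}}
\newcommand{\Mom}{\mathrm{Mom}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

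\title{Round-Optimal Massively Parallel Algorithms\\ for Max-Cut and Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose a weighted graph with $n$ vertices and $m$ edges is spread over machines with $n^{\sigma}$ words of memory each, for an arbitrarily small constant $\sigma>0$. How many rounds does it take to find a large cut? We answer this for max-cut and for every maximum constraint satisfaction problem (CSP) in the massively parallel computation (MPC) model:
\begin{itemize}
\item We give an $O(\log\log n)$-round algorithm with $O(m)+n^{1+o(1)}$ total space which outputs a $0.878$-approximate max-cut of any weighted graph. For every CSP, it comes within $\eps$ of the ratio of the basic semidefinite program, which is the best ratio in polynomial time under the Unique Games Conjecture.
\item We show that $O(1)$ rounds suffice to come within $\eps$ of the ratio of the basic linear program, which is $1/2$ for max-cut. Under the 1-vs-2-cycle conjecture, no $o(\log\log n)$-round algorithm beats that ratio by a constant, for any CSP, even if it only estimates the value. We do not assume component stability.
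\end{itemize}
Menand and Waingarten (2025) gave a constant-round algorithm for max-cut with Euclidean distances as weights. For general graphs, we know of no earlier $o(\log n)$-round algorithm beating $1/2$. Our main tool is a ``pruned'' power method, which solves the semidefinite program with only $O(\log n)$ sequential rounds of sparse matrix products.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

We study max-cut in the massively parallel computation (MPC) model. The input is a graph with non-negative edge weights, and the goal is to split the vertices into two parts so that as much weight as possible crosses. A random cut gives a $1/2$-approximation. Semidefinite programming gives $\alpha_{\rm GW}\approx0.8786$~\cite{GW95}, and doing better is hard under the Unique Games Conjecture~\cite{KKMO07,MOO10}; a recent preprint announces NP-hardness~\cite{Ope26}. The same picture holds for every constraint satisfaction problem (CSP): one ``basic'' semidefinite program (SDP) attains the best polynomial-time ratio under that conjecture~\cite{R08,RS09}.

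An MPC algorithm is \emph{fully scalable} if it works with $n^{\sigma}$ words per machine for any constant $\sigma>0$. Menand and Waingarten~\cite{MW25} gave a fully scalable $O(1)$-round algorithm which outputs a $(1+\eps)$-approximate max-cut when the vertices are points and the weights are their Euclidean distances. Such instances behave like dense graphs, so a small sample determines a good cut. General graphs have no such sample. For them, the ways we know of to beat $1/2$ simulate a parallel SDP solver, such as~\cite{AK16,ALO16}, and take polylogarithmically many rounds. This gives up the main promise of the model, which is to run exponentially faster than a PRAM.
\begin{quote}
Can a fully scalable algorithm match the best polynomial-time approximation for max-cut on every graph in $o(\log n)$ rounds? If so, how few rounds suffice, and which ratios are within reach of $O(1)$ rounds?
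\end{quote}
We answer these questions for all CSPs at once.

\paragraph{The value versus the solution.} A broader question raised in~\cite{MW25} is when estimating the value of an optimization problem is easier than producing a solution. Our algorithms output assignments, and our lower bound applies to estimating the value. So for CSPs in MPC, in the ranges of ratios that we classify, the two tasks take the same number of rounds up to a constant factor.

\subsection{Our Contribution}

A CSP is given by a finite family $\Lambda$ of payoff functions. We write $\alpha_{\lp}\le\alpha_{\sdp}$ for the integrality ratios of its basic linear program (LP) and its basic SDP; the definitions are in Section~\ref{sec:mpc}. For max-cut, $\alpha_{\lp}=1/2$ and $\alpha_{\sdp}\geq\alpha_{\rm GW}$. An instance has $n$ variables and $m$ weighted constraints, with no assumption on degrees. The formal version of our main result is Theorem~\ref{thm:sdp}.

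\begin{theorem}[SDP Ratio (Informal)]\label{thm:sdp-intro}
For every CSP and constant $\eps>0$, a fully scalable MPC algorithm outputs an $(\alpha_{\sdp}-\eps)$-approximate assignment in $O(\log\log n)$ rounds, using $O(m)+n^{1+o(1)}$ total space.
\end{theorem}

The machines run in polynomial time, and the total space is linear once $m\ge n^{1+\Omega(1)}$. We do not know whether the $n^{o(1)}$ overhead can be removed on sparser inputs. For the weaker LP ratio, a simpler algorithm in the spirit of~\cite{Y11} needs neither the overhead nor the $\log\log n$ rounds (Theorem~\ref{thm:lp}).

\begin{theorem}[LP Ratio (Informal)]\label{thm:lp-intro}
For every CSP and constant $\eps>0$, a fully scalable MPC algorithm outputs an $(\alpha_{\lp}-\eps)$-approximate assignment in $O(1)$ rounds, using $O(m+n)$ total space.
\end{theorem}

We then show that nothing lies between these two algorithms. Unconditional super-constant round lower bounds for problems in $\mathsf P$ would separate $\mathsf P$ from $\mathsf{NC}^1$~\cite{RVW18}. We therefore use the standard conjecture that telling one cycle from two cannot be done in $o(\log n)$ rounds. The formal statement is Theorem~\ref{thm:lb}.

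\begin{theorem}[Lower Bound (Informal)]\label{thm:lb-intro}
Assume the 1-vs-2-cycle conjecture. For every CSP and constants $\eps>0$ and $\sigma<1$, no $o(\log\log n)$-round MPC algorithm with $n^{\sigma}$ local space and polynomial total space gives an $(\alpha_{\lp}+\eps)$-approximation to the optimal value.
\end{theorem}

Many conditional MPC lower bounds apply only to ``component-stable'' algorithms~\cite{GKU19,CDP21}. Theorem~\ref{thm:lb-intro} has no such restriction. Together, the three theorems classify the round complexity.

\begin{corollary}\label{cor:class}
Fix a CSP and assume the 1-vs-2-cycle conjecture. The fully scalable round complexity of $\alpha$-approximation is $O(1)$ for $\alpha<\alpha_{\lp}$, and $\Theta(\log\log n)$ for $\alpha_{\lp}<\alpha<\alpha_{\sdp}$. In particular, max-cut takes $\Theta(\log\log n)$ rounds for every $\alpha\in(1/2,\alpha_{\rm GW})$.
\end{corollary}

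For $\alpha>\alpha_{\sdp}$ the problem is Unique-Games-hard~\cite{R08}, so we do not expect polynomial-time machines to solve it in any polynomial number of rounds. The corollary also shows that the constant round count of~\cite{MW25} depends on the geometry: it cannot extend to general weights for any ratio above $1/2$.

\subsection{Technical Overview}\label{sec:overview}

After a standard reduction, we may assume the degrees are bounded. A ball of radius $\Theta(\delta\log n)$ then has $n^{\delta}$ vertices, and all such balls can be collected in $O(\log\log n)$ rounds by doubling. After that, $O(1)$ rounds simulate $\delta\log n$ steps of any process in which vertices exchange short messages with their neighbors. So we need to solve the SDP in $O(\log n)$ such steps, which is the time for a constant number of runs of the power method. There are two obstacles.
\begin{itemize}
\item \textbf{Challenge \#1: Depth.} Solvers based on matrix multiplicative weights~\cite{AK16,S10} use $\Theta(\log n)$ iterations at constant accuracy, and each applies a matrix polynomial of degree up to $\Theta(\log n)$. Compressing $\log^2n$ steps still leaves $\log n$ rounds.
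\item \textbf{Challenge \#2: Localization.} One run of the power method has the right depth, but it may concentrate on a few vertices. The SDP bounds the length of each vertex's vector, so such a direction yields almost no gain. Removing those vertices and restarting, as in~\cite{T12}, multiplies the depth by the number of restarts.
\end{itemize}

\paragraph{A Pruned Power Method.} We remove vertices without restarting. Let $M$ be a matrix with $\ip{M}{X^*}\ge\eps N$ for some $N\times N$ positive semidefinite $X^*$ with unit diagonal. Start from a small multiple of the identity and repeatedly multiply by $W=I+\eta(M-\lambda I)$, where $\eta,\lambda=\Theta(\eps)$. Each row has a constant budget for its squared norm summed over time. When it would exceed the budget, we set it to zero forever. If $V_0,V_1,\dots$ are the iterates, the output is $Z=\sum_tV_tV_t^{\top}$, whose diagonal is bounded by design.

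Two facts drive the analysis. First, $\ip{W^2-I}{Z}$ telescopes, and pruning only helps, so each pruned row contributes $\Omega(\eps)$ to $\ip MZ$. Second, $\Omega(\eps N)$ rows are pruned within $O(\log N)$ steps. Otherwise $X^*$ shows that $W$ has an eigenvalue $1+\Omega(\eps^2)$ on the surviving rows. One might fear that the pruning cancels this growth. But read backwards in time, the set of live rows only grows, and then the Rayleigh quotient of the iterate can only increase. So the growth is exponential for \emph{every} pruning schedule, which contradicts the budgets. The matrices $V_t$ are too large to store, so we carry random sketches of them and use a fresh sketch for each pruning decision.

\paragraph{From One Direction to the SDP.} Suppose the current unit vectors are $\eps N$ from optimal. The gradient of the objective, corrected on the diagonal, is then a matrix $M$ as above. Appending a small multiple of the vectors of $Z$ as new coordinates and renormalizing gains $\poly(\eps)\cdot N$. So a constant number of calls suffice. This works for any smooth concave objective made of local terms (Theorem~\ref{thm:structural}), including a penalized form of the basic SDP. We round by folding the instance to constant size, as in~\cite{RS09}.

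\paragraph{The Lower Bound.} An LP gap instance yields a base instance of logarithmic girth with two lifts, one of low value and one of high value. A lift places a permutation on each edge of the base, and we move from one lift to the other by changing these permutations one $3$-cycle at a time. An algorithm must notice some single change, on some edge $e$, with inverse-polynomial advantage. Behind $e$ hangs a tree of depth $L=\Omega(\log n)$. Placing permutations $\pi_1,\dots,\pi_L$ on its levels gives an instance \emph{isomorphic} to the one with the product $\pi_L\cdots\pi_1$ on $e$. After random relabeling, the algorithm sees only the isomorphism class, which is why component stability is not needed. With a commutator trick, it can then multiply $\Omega(\log n)$ arbitrary permutations. Repeating this $O(\log n/\log\log n)$ times walks around a cycle.

\subsection{Related Work}

The closest MPC result on general graphs is by \L\k{a}cki, Mitrovi\'c, Onak and Sankowski~\cite{LMOS20}. They test bipartiteness, which is distinguishing max-cut value $1$ from $1-\eps$, in $O(\log\log n)$ rounds using random walks. Theorem~\ref{thm:lb} shows that this is conditionally optimal. They also prove a conditional lower bound for generating random walks, and the last step of our reduction is of the same kind. Fei and Rubinfeld~\cite{FR26} use the max-cut SDP to analyze a bipartiteness tester, without solving it. For distributed max-cut see~\cite{CLS17}, and for geometric max-cut see~\cite{CJK23,MW25}.

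The basic LP is known to be the threshold for constant-time algorithms on bounded-degree instances~\cite{Y11} and for multi-pass streaming~\cite{FMW25}. In those models, beating it takes polynomial queries or space. Theorem~\ref{thm:lp-intro} is essentially the result of~\cite{Y11} combined with the degree reduction of~\cite{T01}, and we include a short proof for completeness. Our high-girth instances use the same random blow-up as~\cite{Y11}.

Several other ingredients are borrowed. Improving an SDP solution by adding coordinates comes from the Burer--Monteiro method~\cite{BM03,MMMO17}. Collecting balls by doubling is graph exponentiation~\cite{LW10,GU19}, and using a fresh sketch for each adaptive decision is sketch switching~\cite{BJWY20}. Variable folding and the robustness of the basic SDP are from~\cite{RS09}, and the commutator trick follows~\cite{B89,M14}. To our knowledge, the pruned power method with its $O(\log n)$ depth bound, and the reduction through lifts, are new.

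\section{A Local and Pruned Power Method}\label{sec:structural}

We first describe the SDP solver, independently of MPC. Fix a graph $G$ on $[N]$ of constant maximum degree. Throughout the paper, $N$ and $n$ are larger than a constant depending on the fixed parameters. For matrices, $\ip AB=\sum_{i,j}A_{ij}B_{ij}$, $\|A\|_{\max}=\max_{i,j}|A_{ij}|$, and $A_i$ is the $i$-th row. Let $\calE_N$ be the set of Gram matrices of $N$ unit vectors. A matrix is \emph{supported on $G$} if its non-zero entries lie on the diagonal or on edges of $G$.

\begin{definition}[Local Process]\label{def:process}
In a $T$-step local process on $G$, each node holds a state of $\polylog N$ bits, which initially contains its input, its list of neighbors and its private random bits. In each step, each node computes a new state, in polynomial time, from its own state and those of its neighbors.
\end{definition}

\begin{definition}[Local Objective]\label{def:objective}
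A local objective is a continuous function $F\colon\calE_N\to\R$, together with symmetric matrices $H(X)$, such that for all $X,X'\in\calE_N$:
\begin{enumerate}
\item[(L1)] $H(X)$ is supported on $G$, and each of its rows has $\ell_1$ norm at most $1/2$.
\item[(L2)] $0\le F(X)+\ip{H(X)}{X'-X}-F(X')\le N\|X'-X\|_{\max}^2$.
\item[(L3)] Node $i$ can compute row $i$ of $H(X)$, in time polynomial in their bit length, from the entries $X_{jl}$ with $j,l$ equal or adjacent to $i$.
\end{enumerate}
\end{definition}

For example, the max-cut SDP on $G$ is the linear objective whose $H$ is a negative constant multiple of the adjacency matrix.

\subsection{The \textsc{Pruned-Power} Sub-routine}

The sub-routine appears in Figure~\ref{fig:pruned}. It is written in terms of matrices $V_t$ which are never stored. Instead, at time $t$, node $i$ holds the $i$-th rows of $V_tA_s$ and $V_tB_s$ for all $s<T$, along with its two running sums. Multiplying on the left by $W$ combines the rows of neighbors, and multiplying by $P_{t+1}$ is a decision of each node. So each iteration is one step of a local process.

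\begin{figure}[ht]
\begin{framed}
\textbf{Sub-routine} \textsc{Pruned-Power}$(M,\eps)$.

\textbf{Input}: A power of two $\eps\le1/2$, and a symmetric matrix $M$ supported on $G$ whose rows have $\ell_1$ norm at most $1$.

\textbf{Output}: A vector $z_i\in\R^r$ with $\|z_i\|\le1$ at each node $i$.
\begin{enumerate}
\item Set $\lambda=\eps/4$, $\eta=\lambda/4$, $\zeta=\eta\lambda$, $T=\lceil(2/\zeta)\ln(N/\zeta)\rceil$ and $W=I+\eta(M-\lambda I)$. Let $r=\Theta(\eps^{-4}\log(NT))$ be a large enough power of four.
\item Draw independent uniform matrices $A_t,B_t\in\{\pm r^{-1/2}\}^{N\times r}$ for $0\le t<T$. Let $U_0=[N]$ and $V_0=\zeta I$.
\item For $t=0,\dots,T-1$, let $\hat\ell_{t,i}=\|(WV_tA_t)_i\|^2$, and set
\[
U_{t+1}=\Big\{i\in U_t:\ \zeta^2+\sum_{s\le t}\hat\ell_{s,i}\le\tfrac12\Big\},\qquad V_{t+1}=P_{t+1}WV_t,
\]
where $P_{t+1}$ is the diagonal projection onto the coordinates in $U_{t+1}$.
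\item Let $z_i$ be the $i$-th row of $\frac12\sum_{t<T}V_tB_t$. If $\|z_i\|>1$, replace it by $0$.
\end{enumerate}
\end{framed}
\caption{The pruned power method.}\label{fig:pruned}
\end{figure}

\subsection{Main Structural Theorem}

\begin{theorem}\label{thm:structural}
For every local objective $F$ and constant $\eps>0$, there is a local process with $O(\eps^{-6}\log(N/\eps))$ steps after which each node $i$ holds a unit vector $v_i$ of dimension $O(\log N)$. With probability at least $1-1/N$, their Gram matrix $X$ satisfies
\[
F(X)\ \ge\ \max_{X^*\in\calE_N}F(X^*)-\eps N .
\]
\end{theorem}

The process calls \textsc{Pruned-Power} a constant number of times. The proof is in Sections~\ref{sec:outer} and~\ref{sec:inner}. We first derive the MPC algorithms.

\section{$O(\log\log n)$-Round Fully Scalable MPC Algorithm}\label{sec:mpc}

In the MPC model, the input is partitioned arbitrarily among machines with $O(n^{\sigma})$ words of $O(\log n)$ bits each. In a round, every machine computes locally and then sends and receives $O(n^{\sigma})$ words. The total space is the sum of the memories.

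Fix a finite alphabet $\Sigma$ of size $q\geq 2$, an arity $k$, and a finite family $\Lambda$ of rational-valued functions $f\colon\Sigma^k\to[0,1]$, none identically zero. An instance $I$ has $n$ variables and $m\le\poly(n)$ constraints, with repetitions allowed. A constraint $C$ applies some $f_C\in\Lambda$ to an ordered tuple of $k$ distinct variables, and has a positive one-word weight. We write $\Ex_C$ for the weighted average over constraints, $\val_I(x)=\Ex_Cf_C(x)$ and $\opt(I)=\max_x\val_I(x)$. The \emph{degree} of a variable is the number of constraints containing it.

\begin{definition}[Basic Relaxations]\label{def:relax}
An LP solution consists of distributions $y_i$ on $\Sigma$ and $\mu_C$ on $\Sigma^C$, such that the marginal $\mu_C|_i$ equals $y_i$ whenever $i\in C$. Its value is $\Ex_C\Ex_{\mu_C}f_C$. It is an SDP solution if there are also a unit vector $b_0$ and vectors $b_{i,a}$, for $a\in\Sigma$, such that for all $C$, all $i,j\in C$ and all $a,a'\in\Sigma$,
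\[
\ip{b_0}{b_{i,a}}=y_i(a),\qquad \ip{b_{i,a}}{b_{j,a'}}=\Pr_{x\sim\mu_C}[x_i=a,\ x_j=a'].
\]
The optimal values are $\lp(I)$ and $\sdp(I)$. Let
\[
\Gap_{\sdp}(c)=\inf\{\opt(J):\sdp(J)\ge c\},\qquad \alpha_{\sdp}=\inf_J\opt(J)/\sdp(J),
\]
where $J$ ranges over all instances and $\inf\emptyset=1$. Define $\Gap_{\lp}$ and $\alpha_{\lp}$ in the same way.
\end{definition}

\begin{theorem}\label{thm:sdp}
Fix $\Lambda$ and constants $\eps,\sigma\in(0,1)$, and let $0<\delta=\delta(n)\le\sigma/2$. There is a randomized MPC algorithm with $O(n^{\sigma})$ local space and polynomial-time local computation such that:
\begin{itemize}
\item It takes $O(\log\log n+1/\delta)$ rounds and $O(m)+n^{1+\delta}\polylog\, n$ total space.
\item On every instance $I$, it outputs an assignment $x$ with $\Ex[\val_I(x)]\ge\Gap_{\sdp}(\opt(I)-\eps)-\eps$.
\end{itemize}
\end{theorem}

We have $\Gap_{\sdp}(c)\ge\alpha_{\sdp}\cdot c$, and a random assignment shows $\opt(I)=\Omega(1)$. So taking $\delta=1/\log\log n$ gives Theorem~\ref{thm:sdp-intro}. Hidden constants depend on $\Lambda,\eps$ and $\sigma$. In the proofs we assume $\eps$ is small and obtain errors $O(\eps)$, which suffices after rescaling.

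\subsection{MPC Preliminaries}

Sorting, prefix sums, broadcasting $\polylog\,n$ words, and answering a batch of table look-ups each take $O(1)$ rounds, with total space linear in the input and output~\cite{GSZ11}. We use three consequences of these primitives.

\begin{lemma}[Round Compression]\label{lem:compress}
An $O(\log n)$-step local process on $N=O(n)$ nodes can be simulated in $O(\log\log n+1/\delta)$ rounds with $n^{1+\delta}\polylog\,n$ total space.
\end{lemma}
\begin{proof}
Let $\Delta$ be the maximum degree, and let $R$ be the largest power of two with $(\Delta+1)^R\le n^{\delta}$, or $R=1$ if there is none. Then $R=\Omega(\delta\log n)$. A node finds its ball of radius $2s$ by looking up the radius-$s$ balls of the nodes in its radius-$s$ ball, which returns at most $(\Delta+1)^{2s}$ names. After $O(\log\log n)$ rounds, every node knows its ball of radius $R$. It can now look up all states in this ball and compute its own state $R$ steps later. Repeating this $O(1/\delta)$ times completes the simulation.
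\end{proof}

\begin{lemma}[Degree Reduction, after~\cite{T01}]\label{lem:degree}
In $O(1)$ rounds and $O(m+n)$ total space, one can compute an unweighted instance $I'$ of maximum degree $D=O(1)$, whose at most $2n$ variables are copies of the variables of $I$. For an assignment $x'$ of $I'$, let $\dec(x')$ give each variable of $I$ the value of an independent uniformly random copy. With probability at least $1-2\eps$, the instance $I'$ has $m'=\Theta(n)$ constraints, and every $x'$ satisfies
\[
\big|\val_{I'}(x')-\Ex\,\val_I(\dec(x'))\big|\le2\eps .
\]
In this case, $\opt(I')\ge\opt(I)-2\eps$.
\end{lemma}

The proof is in Appendix~\ref{app:degree}. For rounding, suppose each variable of $I'$ has a \emph{label} from a set of constant size. Suppose also that a set of at least $(1-\eps)m'$ constraints is designated \emph{good}, and that each good constraint has $k$ distinct labels. The \emph{folded instance} $J$ consists of the good constraints, with each variable replaced by its label.

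\begin{lemma}[Folding]\label{lem:fold}
Given only $I'$ and the labels, $O(1)$ rounds and $O(n)$ total space suffice to compute an assignment $x'$ with $\val_{I'}(x')\ge\opt(J)-\eps$.
\end{lemma}
\begin{proof}
Count the constraints of $I'$ having each payoff function and each tuple of labels. From these $O(1)$ counts, one machine finds by enumeration the best assignment that depends only on the labels. An optimal assignment of $J$ gives a candidate of value at least $(1-\eps)\opt(J)$.
\end{proof}

\subsection{Writing the Basic SDP as a Local Objective}\label{sec:objective}

We may assume $\Sigma=\F_2^b$. Otherwise, compose the payoff functions with a surjection $\F_2^b\to\Sigma$. This preserves $\opt$. It does not increase $\sdp$, since an SDP solution pushes forward by summing vectors over each fiber. So it does not decrease $\Gap_{\sdp}$.

For $S\in\F_2^b$, let $\chi_S(a)=(-1)^{\ip Sa}$. For a distribution $\mu$ on $\Sigma^C$, let $\Mom(\mu)$ be the $kq\times kq$ matrix whose entry at $((i,S),(j,S'))$ is $\Ex_{x\sim\mu}\chi_S(x_i)\chi_{S'}(x_j)$. Approximate agreement with these matrices is enough for the SDP. The next lemma is a form of the robustness theorem of~\cite{RS09}, and is proved in Appendix~\ref{app:robust}.

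\begin{lemma}[Robustness]\label{lem:robust}
Let $J$ be an instance, and let $w_{i,S}$ be vectors such that $w_{i,0}=w_0$ is the same for all $i$. Suppose each constraint $C$ has a distribution $\mu_C$ such that the Gram matrix of $(w_{i,S})_{i\in C,S}$ is entrywise within $\kappa\le(kq)^{-2}$ of $\Mom(\mu_C)$. Then $\sdp(J)\ge\Ex_C\Ex_{\mu_C}f_C-(kq)^2\kappa$.
\end{lemma}

A single vector $w_0$ would be a node of unbounded degree. We therefore give each variable its own copy, and tie the copies together with an expander. Pad $I'$ with isolated variables so that their number is a perfect square. Let $\Gamma$ be the explicit $8$-regular expander of~\cite{GG81} on the variables, with loops removed. Its constant spectral gap means that any vectors $u_i$ with mean $\bar u$ satisfy
\begin{equation}\label{eq:poincare}
\sum_i\|u_i-\bar u\|^2\le O(1)\sum_{ij\in\Gamma}\|u_i-u_j\|^2 .
\end{equation}
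The graph $G$ has $N=\Theta(n)$ nodes $(i,S)$. We join $(i,S)$ and $(j,S')$ if a constraint contains both $i$ and $j$, allowing $i=j$. We also join $(i,0)$ and $(j,0)$ for $ij\in\Gamma$. Let $X[C]$ be the principal submatrix of $X$ on the nodes of $C$. For a large constant $K$, define
\[
\phi_C(Y)=\max_{\mu}\Big\{\Ex_{\mu}f_C-K\|Y-\Mom(\mu)\|_F^2\Big\},\qquad
\Phi(X)=\sum_C\phi_C(X[C])-K\sum_{ij\in\Gamma}\big(2-2X_{(i,0),(j,0)}\big).
\]

\begin{claim}\label{cl:local}
For some constant $K'$, the function $\Phi/K'$ is a local objective on $G$. Moreover, $\max_{\calE_N}\Phi\ge m'\cdot\opt(I')$.
\end{claim}
\begin{proof}
Let $\mu_Y$ be a maximizer in $\phi_C(Y)$. It is found by solving a convex quadratic program of constant size, with a fixed rule for ties. Let $H_C(Y)=2K(\Mom(\mu_Y)-Y)$. Using $\mu_Y$ as a candidate for $Y'$ gives
\[
\phi_C(Y')\ge\phi_C(Y)+\ip{H_C(Y)}{Y'-Y}-K\|Y'-Y\|_F^2 .
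\]
The function $\phi_C$ is concave, being a partial maximum of a jointly concave function. The display gives a smooth lower bound which touches it at $Y$, so $H_C(Y)$ is its gradient there. Hence also $\phi_C(Y')\le\phi_C(Y)+\ip{H_C(Y)}{Y'-Y}$.

The expander term is linear, the entries of $H_C(X[C])$ are at most $4K$ in absolute value, and each node lies in at most $D$ constraints. So (L1)--(L3) hold after dividing by a constant. Finally, for an optimal assignment $x$, the matrix with entries $\chi_S(x_i)\chi_{S'}(x_j)$ lies in $\calE_N$ and pays no penalty when each $\mu$ is the point mass on $x|_C$.
\end{proof}

\subsection{Main MPC Algorithm and Proof of Theorem~\ref{thm:sdp}}

The algorithm appears in Figure~\ref{fig:mpc}. It uses a large constant $d$, which is a power of four. For $u\in\R^d$, let $\rd(u)=0$ if $\|u\|>2$. Otherwise, let $\rd(u)$ be $u$ with each coordinate rounded toward zero to a multiple of $1/d$.

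\begin{figure}[ht]
\begin{framed}
\textbf{MPC Algorithm} \textsc{Max-CSP}.

\textbf{Input}: An instance $I$. \qquad \textbf{Output}: An assignment $x$.
\begin{enumerate}
\item Compute $I'$ by Lemma~\ref{lem:degree}, and build $G$.
\item\label{ln:solve} Simulate the process of Theorem~\ref{thm:structural} for $\Phi/K'$ using Lemma~\ref{lem:compress}. Use a constant accuracy small enough that the vectors $v_{i,S}$ maximize $\Phi$ to within $\eps m'$.
\item Broadcast a $d$-row matrix $\Pi$ with independent uniform entries $\pm d^{-1/2}$. Label each variable $i$ by $(\rd(\Pi v_{i,S}))_{S\ne0}$ and an independent uniform color in $[\lceil k^2/\eps^2\rceil]$.
\item Compute $x'$ by Lemma~\ref{lem:fold}, and output $x=\dec(x')$.
\end{enumerate}
\end{framed}
\caption{The MPC algorithm attaining the basic SDP ratio.}\label{fig:mpc}
\end{figure}

\subsubsection{Correctness Guarantee}

Assume that Lemma~\ref{lem:degree} and Line~\ref{ln:solve} succeed. Let $X$ be the Gram matrix of the $v_{i,S}$, and let $\mu_C=\mu_{X[C]}$. By Claim~\ref{cl:local}, $\Phi(X)\ge m'(\opt(I')-\eps)$. Penalties are non-negative and payoffs are at most $1$, so
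\begin{equation}\label{eq:near}
\Ex_C\Ex_{\mu_C}f_C\ge\opt(I')-\eps,\qquad
\sum_C\|X[C]-\Mom(\mu_C)\|_F^2+\sum_{ij\in\Gamma}\|v_{i,0}-v_{j,0}\|^2\le\frac{2m'}{K}.
\end{equation}
By (\ref{eq:poincare}) and averaging over $j$, some unit vector $u=v_{j,0}$ has $\sum_i\|v_{i,0}-u\|^2=O(m'/K)$. For the analysis, replace every $v_{i,0}$ by $u$. Let $e_C$ be the largest entrywise difference between the resulting Gram matrix on $C$ and $\Mom(\mu_C)$. Then
\[
e_C\le\|X[C]-\Mom(\mu_C)\|_F+2\max_{i\in C}\|v_{i,0}-u\|,\qquad\text{so}\qquad \Ex_Ce_C^2=O(D/K).
\]
Let $\kappa=\eps/(kq)^2$. We call $C$ good if the following three conditions hold.
\begin{itemize}
\item We have $e_C\le\kappa/3$. For large $K$, this fails for at most an $\eps^2$ fraction of the constraints.
\item The map $\Pi$ changes each inner product among the vectors of $C$ (with $u$ in place of $v_{i,0}$) by at most $\kappa/3$. Each change has mean zero and variance at most $2/d$. For large $d$, this condition fails with probability at most $\eps^2$.
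\item The variables of $C$ have distinct colors. This fails with probability at most $\eps^2$.
\end{itemize}
By Markov's inequality, with probability at least $1-3\eps$, all but an $\eps$ fraction of the constraints are good.

For a good constraint, the projected vectors have norm at most $2$. So $\rd$ changes their inner products by at most $4/\sqrt d$, which is at most $\kappa/3$ for large $d$. In the folded instance $J$, give each label the vectors it records, and let $w_0=\rd(\Pi u)$. Then Lemma~\ref{lem:robust} applies with error $\kappa$. Restricting to good constraints lowers the average in (\ref{eq:near}) by at most $\eps$, so
\[
\sdp(J)\ge\opt(I')-3\eps\ge\opt(I)-5\eps .
\]
By Lemma~\ref{lem:fold}, $\val_{I'}(x')\ge\Gap_{\sdp}(\opt(I)-5\eps)-\eps$. Decoding loses at most $2\eps$ in expectation. The failure events have total probability $O(\eps)$, so $\Ex[\val_I(x)]\ge\Gap_{\sdp}(\opt(I)-5\eps)-O(\eps)$.

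\subsubsection{Round and Space Guarantees}

The constants are chosen in the order $D$, $K$, $K'$, and then the accuracy in Line~\ref{ln:solve}. The constant $d$ depends only on $\eps,k,q$, so the number of labels is constant. Line~\ref{ln:solve} simulates an $O(\log n)$-step process, so Lemma~\ref{lem:compress} gives the stated bounds. Each ball fits on a machine because $\delta\le\sigma/2$. The other lines take $O(1)$ rounds and $O(m)+n\,\polylog\,n$ space. This proves Theorem~\ref{thm:sdp}. \qed

\section{$O(1)$-Round Algorithm for the Basic LP}\label{sec:lp}

Without the semidefinite constraint, each variable can find an improving direction by itself, and the power method is not needed.

\begin{theorem}\label{thm:lp}
Fix $\Lambda$ and constants $\eps,\sigma\in(0,1)$. There is an $O(1)$-round MPC algorithm with $O(n^{\sigma})$ local space and $O(m+n)$ total space which outputs $x$ with $\Ex[\val_I(x)]\ge\Gap_{\lp}(\opt(I)-\eps)-\eps$.
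\end{theorem}
\begin{proof}
Compute $I'$ by Lemma~\ref{lem:degree}, and let $K=\lceil kq/\eps^2\rceil$. For distributions $y=(y_i)$ on $\Sigma$, let
\[
\Psi(y)=\sum_C\max_{\mu}\Big\{\Ex_{\mu}f_C-K\sum_{i\in C}\|y_i-\mu|_i\|^2\Big\}.
\]
Let $\mu_C$ be the maximizers at $y$, and let $g_i=2K\sum_{C\ni i}(\mu_C|_i-y_i)$. As in Claim~\ref{cl:local}, we have $\max\Psi\ge m'\opt(I')$ and
\[
0\le\Psi(y)+\ip{g}{y'-y}-\Psi(y')\le K\sum_C\sum_{i\in C}\|y_i'-y_i\|^2 .
\]
Run the Frank--Wolfe method from uniform distributions with step $\theta=\eps/(4Kk)$. That is, replace each $y_i$ by $(1-\theta)y_i+\theta\mathbf 1_a$, where $a$ maximizes $g_i(a)$. A step takes $O(1)$ rounds. By the display, it changes the gap $\xi=\max\Psi-\Psi(y)$ to at most $(1-\theta)\xi+2Kk\theta^2m'$. Initially $\xi\le(1+2Kk)m'$, so after $O(1)$ steps $\xi\le\eps m'$.

As in (\ref{eq:near}), we then have $\Ex_C\Ex_{\mu_C}f_C\ge\opt(I')-\eps$ and $\Ex_C\sum_{i\in C}\|y_i-\mu_C|_i\|^2\le2/K$. By Cauchy--Schwarz, the total variation distances between $y_i$ and $\mu_C|_i$, summed over $i\in C$, are at most $\eps$ on average over $C$. Resampling each coordinate through an optimal coupling gives distributions $\nu_C$ with marginals exactly $y_i$ and value at least $\opt(I')-2\eps$.

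After $O(1)$ steps, $y_i$ lies in a set of constant size. Label $i$ by $y_i$ and a random color as in Figure~\ref{fig:mpc}, and call a constraint good if its colors are distinct. With probability at least $1-\eps$, all but an $\eps$ fraction are good. The $\nu_C$ then show that the folded instance has $\lp(J)\ge\opt(I')-3\eps$. Apply Lemma~\ref{lem:fold} and decode as before.
\end{proof}

\section{Proof of Theorem~\ref{thm:structural}}\label{sec:outer}

The theorem follows from the next guarantee for \textsc{Pruned-Power}, whose proof is in Section~\ref{sec:inner}.

\begin{lemma}[Main Lemma]\label{lem:main}
Let $M$ and $\eps$ be as in Figure~\ref{fig:pruned}, and suppose $\ip M{X^*}\ge\eps N$ for some $X^*\in\calE_N$. With probability at least $1-N^{-2}$, the Gram matrix $Z$ of the output satisfies $\ip MZ\ge2^{-10}\eps^2N$.
\end{lemma}

\paragraph{Process.} Assume $\eps\le1/2$ is a power of two. We will obtain error $3\eps N$. Let $\gamma=2^{-11}\eps^2$, and choose a power of two $\theta$ such that $\rho=\theta^2$ lies in $(\gamma/144,\gamma/36]$. Start with $v_i=(1)\in\R^1$ for all $i$. Repeat the following $\lceil1/(2\rho\gamma)\rceil=O(\eps^{-4})$ times, where $X$ is the current Gram matrix.
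\begin{enumerate}
\item Let $H=H(X)$, $h_i=\sum_jH_{ij}X_{ij}$ and $M=H-\mathrm{diag}(h)$. By (L1), the rows of $M$ have $\ell_1$ norm at most $1$. Round each entry toward zero to a multiple of $2^{-\lceil2\log_2N\rceil}$, obtaining $\hat M$.
\item Run \textsc{Pruned-Power}$(\hat M,\eps)$ with fresh randomness, obtaining vectors $z_i$ with Gram matrix $Z$.
\item Let $\rho_i=\rho\|z_i\|^2\le\rho$, and replace $v_i$ by the concatenation
\[
v_i'=\frac{\big((1-\rho_i)v_i,\ 2\theta z_i\big)}{1+\rho_i}.
\]
\end{enumerate}
The new vectors are unit vectors, since $(1-\rho_i)^2+4\rho_i=(1+\rho_i)^2$.

By (L3), this is a local process with $O(\eps^{-4}T)=O(\eps^{-6}\log(N/\eps))$ steps. The arithmetic is exact. Inside \textsc{Pruned-Power}, all numbers are dyadic with $O(T\log N)$ bits, and a node holds $O(Tr)$ of them. Each update appends $r$ coordinates to $v_i$ and adds $O(T\log N)$ bits to its existing ones. So the states have $\polylog\,N$ bits.

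\subsection{The Effect of One Update}

\begin{claim}\label{cl:update}
The new Gram matrix $X'$ satisfies $\|X'-X\|_{\max}\le8\rho$ and $\ip H{X'-X}\ge4\rho\ip MZ-8\rho^2N$.
\end{claim}
\begin{proof}
With $u_i=2\rho_i/(1+\rho_i)\in[0,2\rho]$, we have
\[
X'_{ij}=(1-u_i)(1-u_j)X_{ij}+\frac{4\rho Z_{ij}}{(1+\rho_i)(1+\rho_j)} .
\]
Since $|X_{ij}|,|Z_{ij}|\le1$, the first bound follows. Next, $0\le2\rho_i-u_i\le2\rho^2$, so $(1-u_i)(1-u_j)$ is within $8\rho^2$ of $1-2\rho_i-2\rho_j$. The second term is within $8\rho^2$ of $4\rho Z_{ij}$. Therefore
\[
\Big|X'_{ij}-X_{ij}-4\rho\Big(Z_{ij}-\frac{Z_{ii}+Z_{jj}}2X_{ij}\Big)\Big|\le16\rho^2 .
\]
Multiply by $H_{ij}$ and sum. By symmetry, the main term is $4\rho(\ip HZ-\sum_ih_iZ_{ii})=4\rho\ip MZ$. The error is at most $16\rho^2\cdot N/2$ by (L1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structural} assuming Lemma~\ref{lem:main}}

Let $X^*$ maximize $F$, and let $\xi=F(X^*)-F(X)$ be the current gap. Since $X^*$ has unit diagonal and $\sum_ih_i=\ip HX$, condition (L2) gives
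\[
\xi\le\ip H{X^*-X}=\ip M{X^*}\le N .
\]
Rounding $M$ to $\hat M$ changes its inner product with $X^*$ or $Z$ by at most $1$.

Suppose $\xi\ge2\eps N$. Then $\ip{\hat M}{X^*}\ge\eps N$. By Lemma~\ref{lem:main}, except with probability $N^{-2}$, we get $\ip MZ\ge2\gamma N-1\ge\gamma N$. By (L2) and Claim~\ref{cl:update},
\[
F(X')-F(X)\ge4\rho\gamma N-8\rho^2N-64\rho^2N\ge2\rho\gamma N .
\]
Whatever $\xi$ is, (L1), (L2) and Claim~\ref{cl:update} also give $F(X')-F(X)\ge-4\rho N-64\rho^2N\ge-\eps N$.

With probability at least $1-1/N$, none of the $O(1)$ uses of Lemma~\ref{lem:main} fails. If every iteration starts with $\xi\ge2\eps N$, the total gain is at least $N$, and the final gap is zero. Otherwise, consider the last iteration which starts with $\xi<2\eps N$. It ends with $\xi\le3\eps N$, and later iterations only decrease the gap. \qed

\section{Proof of Lemma~\ref{lem:main}}\label{sec:inner}

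\paragraph{Notation.} We use the notation of Figure~\ref{fig:pruned}, with $P_0=I$. The operator norm of $M$ is at most $1$, so $W$ is positive definite. Let
\[
\ell_{t,i}=\|(WV_t)_i\|^2,\qquad Z^{\circ}=\sum_{t<T}V_tV_t^{\top},\qquad \beta=2^{-8}\eps^2 .
\]
Node $i$ is \emph{pruned at time $t$} if $i\in U_t\setminus U_{t+1}$. Let $p=N-|U_T|$ be the number of pruned nodes.

A random sign matrix with $r$ columns preserves the squared norm of a fixed row vector up to a factor $1\pm\beta$, except with probability $2e^{-\Omega(\beta^2r)}$~\cite{A03}. The matrix $V_t$ depends only on $A_0,\dots,A_{t-1}$, so this applies to the rows of $WV_t$ and the sketch $A_t$. No $V_t$ depends on any $B_s$. So it also applies to sums and differences of rows of $[V_0\,|\cdots|\,V_{T-1}]$, sketched by the stacked matrices $B_t$. By a union bound and polarization, with probability at least $1-N^{-2}$:
\begin{enumerate}
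\item[(E1)] $\frac12\ell_{t,i}\le\hat\ell_{t,i}\le\frac32\ell_{t,i}$ for all $t$ and $i$.
\item[(E2)] The Gram matrix $\tilde Z$ of the rows of $\sum_tV_tB_t$ satisfies $|\tilde Z_{ij}-Z^{\circ}_{ij}|\le\beta(Z^{\circ}_{ii}+Z^{\circ}_{jj})/2$ for all $i,j$.
\end{enumerate}
We assume these events from now on.

\begin{claim}\label{cl:budget}
Every $i$ has $Z^{\circ}_{ii}\le1$ and $\|(V_T)_i\|\le1$. If $i$ is pruned at time $t$, then $Z^{\circ}_{ii}+\ell_{t,i}\ge1/3$.
\end{claim}
\begin{proof}
Let $t\le T$ be the last time with $i\in U_t$. Row $i$ is zero after time $t$. By the pruning rule and (E1),
\[
\sum_{s\le t}\|(V_s)_i\|^2=\zeta^2+\sum_{s<t}\ell_{s,i}\le2\Big(\zeta^2+\sum_{s<t}\hat\ell_{s,i}\Big)\le1 .
\]
If $t<T$, the left side equals $Z^{\circ}_{ii}$, and $Z^{\circ}_{ii}+\ell_{t,i}\ge\frac23(\zeta^2+\sum_{s\le t}\hat\ell_{s,i})>\frac13$.
\end{proof}

The two facts from the overview are the following lemmas.

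\begin{lemma}\label{lem:energy}
$\ip M{Z^{\circ}}\ge\lambda p/6-\lambda^2N/32$.
\end{lemma}

\begin{lemma}\label{lem:many}
$p\ge\lambda N$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:main} assuming Lemmas~\ref{lem:energy} and~\ref{lem:many}]
The lemmas give $\ip M{Z^{\circ}}\ge\lambda^2N/8=2^{-7}\eps^2N$. By (E2) and Claim~\ref{cl:budget}, $\|\tilde Z-Z^{\circ}\|_{\max}\le\beta$. So no output vector is replaced by zero, and $Z=\tilde Z/4$. Hence $\ip MZ\ge(2^{-7}\eps^2-\beta)N/4=2^{-10}\eps^2N$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:energy}}

Let $\mathcal L$ be the sum of $\ell_{t,i}$ over all pairs such that $i$ is pruned at time $t$. The matrix $V_{t+1}$ is obtained from $WV_t$ by zeroing rows, including those pruned at time $t$. Therefore
\[
\ip{W^2-I}{Z^{\circ}}=\sum_{t<T}\big(\|WV_t\|_F^2-\|V_t\|_F^2\big)\ge\mathcal L+\|V_T\|_F^2-\|V_0\|_F^2\ge\mathcal L-\zeta^2N .
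\]
On the other hand, $M-\lambda I$ has operator norm at most $2$ and $4\eta=\lambda$, so
\[
W^2-I=2\eta(M-\lambda I)+\eta^2(M-\lambda I)^2\preceq2\eta M-\eta\lambda I .
\]
Since $Z^{\circ}\succeq0$, we can combine the two displays. By Claim~\ref{cl:budget},
\[
2\eta\ip M{Z^{\circ}}\ge\eta\lambda\,\mathrm{tr}\,Z^{\circ}+\mathcal L-\zeta^2N\ge\eta\lambda p/3-\zeta^2N .
\]
Divide by $2\eta$, and note that $\zeta^2/(2\eta)=\eta\lambda^2/2\le\lambda^2/32$. \qed

\subsection{Proof of Lemma~\ref{lem:many}}

Suppose $p<\lambda N=\eps N/4$. The entries of $X^*$ lie in $[-1,1]$. So zeroing $p$ rows and columns of $M$ changes $\ip M{X^*}$ by at most $2p$, which gives $\ip{P_TMP_T}{X^*}\ge2\lambda N$. Since $X^*\succeq0$ has trace $N$, there is a unit vector $y_T$ supported on $U_T$ with $y_T^{\top}My_T\ge2\lambda$. Thus $y_T^{\top}Wy_T\ge1+\eta\lambda=1+\zeta$.

Going backwards in time, define $y_t=P_tWy_{t+1}$, so that $V_T^{\top}y_T=\zeta y_0$. We show by downward induction on $t$ that
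\begin{equation}\label{eq:rayleigh}
y_t^{\top}Wy_t\ge(1+\zeta)\|y_t\|^2\qquad\text{and}\qquad\|y_t\|\ge(1+\zeta)^{T-t}.
\end{equation}
This holds for $t=T$. For the inductive step, let $W_t=P_tWP_t\succeq0$ and $a_j=y_{t+1}^{\top}W_t^{\,j}y_{t+1}$. The vector $y_{t+1}$ is supported on $U_{t+1}\subseteq U_t$, so $y_t=W_ty_{t+1}$. Hence
\[
a_0=\|y_{t+1}\|^2,\qquad a_1=y_{t+1}^{\top}Wy_{t+1},\qquad a_2=\|y_t\|^2,\qquad a_3=y_t^{\top}Wy_t .
\]
Cauchy--Schwarz in the eigenbasis of $W_t$ gives $a_j^2\le a_{j-1}a_{j+1}$. So $a_3/a_2\ge a_2/a_1\ge a_1/a_0\ge1+\zeta$, which proves (\ref{eq:rayleigh}) for $t$.

By the choice of $T$, we conclude that $\|V_T^{\top}y_T\|\ge\zeta(1+\zeta)^T\ge N$. But Claim~\ref{cl:budget} gives $\|V_T\|_F\le\sqrt N$, a contradiction. \qed

\section{Lower Bound Beyond the Basic LP}\label{sec:lb}

In this section, MPC algorithms may be randomized and non-uniform, and local computation is unrestricted. We use the following standard conjecture; see, for example,~\cite{RVW18,GKU19}.

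\begin{conjecture}[1-vs-2 Cycles]\label{conj}
For every constant $\sigma<1$, no MPC algorithm with $O(t^{\sigma})$ local space, $\poly(t)$ total space and $o(\log t)$ rounds distinguishes, with high probability, one cycle of length $t$ from two cycles of length $t/2$.
\end{conjecture}

\begin{theorem}\label{thm:lb}
Fix $\Lambda$ and constants $\sigma<1$ and $c>s$. Suppose some instance $I$ has $\opt(I)<s$, and either $\lp(I)>c$ or $\lp(I)=c=1$. Under Conjecture~\ref{conj}, no MPC algorithm with $O(n^{\sigma})$ local space, $\poly(n)$ total space and $o(\log\log n)$ rounds distinguishes instances with $\opt\ge c$ from instances with $\opt\le s$ with probability $2/3$. This holds even for unweighted instances with $O(n)$ constraints.
\end{theorem}

If $\alpha>\alpha_{\lp}$, then some $I$ has $\opt(I)<\alpha\cdot\lp(I)$, and we may choose $c$ and $s$ as above with $s<\alpha c$. An $\alpha$-approximation of the value solves this gap problem, which gives Theorem~\ref{thm:lb-intro}. So does an algorithm which outputs an assignment of expected value at least $\alpha\cdot\opt$, after $O(1)$ parallel repetitions. Together with Theorems~\ref{thm:sdp} and~\ref{thm:lp}, this gives Corollary~\ref{cor:class}. For max-cut, large cliques allow $c=1$ and any $s\in(1/2,1)$.

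\subsection{A High-Girth Instance and Its Lifts}

The \emph{factor graph} of an instance joins each constraint to its variables. Fix an optimal rational LP solution of $I$, and let $h$ be a common denominator of its probabilities.

\begin{lemma}\label{lem:base}
For every large $\nu$, there is an unweighted instance $\calB$ with $\Theta(\nu)$ variables and $\Theta(\nu)$ constraints such that its factor graph has girth $\Omega(\log\nu)$, $\opt(\calB)\le s$, and $\calB$ has an LP solution of value at least $c$ whose probabilities are multiples of $1/h$.
\end{lemma}
\begin{proof}
Make $\nu$ copies of each variable of $I$. For a large constant $A$, draw $A\nu$ constraints of $I$ independently by weight, and apply each to independent uniform copies of its variables. Copies inherit the LP solution of $I$.

Under any fixed assignment of the copies, a sampled constraint has expected payoff at most $\opt(I)$. Apply Hoeffding's inequality with a union bound over the $q^{O(\nu)}$ assignments. With probability $1-o(1)$, the optimum is below $s$ by a constant margin. Likewise, the inherited LP value exceeds $c$ by a constant margin, or is exactly $1$ if $\lp(I)=1$.

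A cycle through $j$ constraints is specified by a sequence of $j$ constraints and two positions in each. It requires $j$ independent coincidences of copy indices. So the expected number of such cycles is at most $(A\nu)^jk^{2j}\nu^{-j}=(Ak^2)^j$. With probability at least $1/2$, there are $O(\sqrt\nu)$ cycles with $(Ak^2)^j\le\sqrt\nu$. Delete one constraint from each. This changes all values by $o(1)$, and an LP value of $1$ remains $1$.
\end{proof}

\begin{definition}[Lift]
A $Q$-lift of $\calB$ is given by permutations $\pi_{ab}=\pi_{ba}^{-1}$ of $[Q]$, one pair for each edge $ab$ of the factor graph. Its factor graph has nodes $(a,x)$ for $x\in[Q]$, and joins $(a,x)$ to $(b,\pi_{ab}(x))$. Each copy of a constraint keeps its payoff function and the order of its arguments.
\end{definition}

Given permutations $g_a$, one for each node, we may \emph{relabel} a lift by replacing each $\pi_{ab}$ with $g_b\pi_{ab}g_a^{-1}$. The result is an isomorphic instance, via $(a,x)\mapsto(a,g_a(x))$.

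\begin{lemma}\label{lem:hybrid}
Let $Q>q$ be a multiple of $h$. There is a sequence of $O(Q\nu)$ many $Q$-lifts of $\calB$, the first with $\opt\le s$ and the last with $\opt\ge c$, such that each is obtained from the previous one by replacing a single $\pi_{ab}$ with $\tau\pi_{ab}$ for some $3$-cycle $\tau$.
\end{lemma}
\begin{proof}
The first lift has the identity on every edge. It consists of $Q$ disjoint copies of $\calB$, so its optimum is at most $s$.

For the last, let $(y_i,\mu_C)$ be the LP solution of $\calB$. Choose maps $\varphi_i\colon[Q]\to\Sigma$ and $\psi_C\colon[Q]\to\Sigma^C$ which send the uniform distribution to $y_i$ and $\mu_C$. Since $\mu_C|_i=y_i$, there are permutations $\pi_{Ci}$ with $\varphi_i(\pi_{Ci}(x))=\psi_C(x)_i$ for all $x$. In the resulting lift, the assignment $(i,x)\mapsto\varphi_i(x)$ has exactly the value of the LP solution.

As $Q>q$, some transposition preserves $\varphi_i$. Composing with it if necessary, we may take every $\pi_{Ci}$ to be even. An even permutation of $[Q]$ is a product of at most $Q$ many $3$-cycles, and we apply these one at a time.
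\end{proof}

\subsection{Multiplying Permutations}

Suppose an algorithm $\mathcal A$ solves the gap problem in $R(n)$ rounds. Choose a constant $\gamma>0$ with $\sigma'=(1+\gamma)\sigma<1$. Let $Q$ be a large multiple of $h$, and take $\nu=\lceil Q^{\gamma}\rceil$. All $Q$-lifts of $\calB$ have the same number $n=\Theta(Q^{1+\gamma})$ of variables and the same number of constraints. Choose $L=\Theta(\log Q)$ so that the girth of $\calB$ exceeds $2L+1$. The algorithms below use $O(Q^{\sigma'})$ local space and $\poly(Q)$ total space. Permutations are given as tables.

\begin{lemma}\label{lem:promise}
There are a $3$-cycle $\tau$ and an algorithm with $R(n)+O(1)$ rounds which, given permutations $\pi_1,\dots,\pi_L$ of $[Q]$, distinguishes $\pi_L\cdots\pi_1=\id$ from $\pi_L\cdots\pi_1=\tau$ with error probability at most $Q^{-5}$.
\end{lemma}
\begin{proof}
For a lift $J$, let $\mathrm{acc}(J)$ be the probability that $\mathcal A$ accepts $J$ after its variable names and the order of its constraints are permuted uniformly at random. If $\mathcal A$ exceeds its resources outside the promise, we stop it and reject. The number $\mathrm{acc}(J)$ depends only on the isomorphism class of $J$. It increases by at least $1/3$ along the sequence of Lemma~\ref{lem:hybrid}. So two consecutive lifts $J_0,J_1$, which differ on one edge $e=ab$, satisfy
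\[
\mathrm{acc}(J_1)-\mathrm{acc}(J_0)=\Omega(1/(Q\nu)).
\]

Remove $e$ from the factor graph of $\calB$, and consider the nodes within distance $L$ of $b$. By the girth bound, they induce a tree rooted at $b$ which does not contain $a$. Every non-tree edge other than $e$ has each of its endpoints either at depth $L$ or outside the tree. Working down from $b$, we can relabel $J_0$ so that $e$ and all tree edges carry the identity. Apply the same relabeling to $J_1$. It then agrees with $J_0$, except that $\pi_{ab}$ is a $3$-cycle, which we call $\tau$.

Given $\pi_1,\dots,\pi_L$, let $J_{\pi}$ be $J_0$ with $\pi_j$ placed on every tree edge from depth $j-1$ to depth $j$. Consider relabeling $J_{\pi}$ by $\pi_L\cdots\pi_{j+1}$ at each node of depth $j<L$, and by the identity at all other nodes. A tree edge into depth $j$ then carries
\[
(\pi_L\cdots\pi_{j+1})\,\pi_j\,(\pi_L\cdots\pi_j)^{-1}=\id .
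\]
The edge $e$ carries $\pi_L\cdots\pi_1$, and all other edges are unchanged. So $J_{\pi}$ is isomorphic to $J_0$ if the product is the identity, and to $J_1$ if the product is $\tau$.

The algorithm has $J_0$, the tree, $\tau$ and the threshold $(\mathrm{acc}(J_0)+\mathrm{acc}(J_1))/2$ built in. It constructs $J_{\pi}$ in $O(1)$ rounds, since each edge of $J_{\pi}$ needs at most one table look-up. It then runs $\poly(Q)$ independent copies of $\mathcal A$ in parallel, each on a random renaming and reordering of $J_{\pi}$. These are obtained by sorting random $O(\log Q)$-bit keys, for which ties have negligible probability. Finally, it compares the acceptance frequency with the threshold. Hoeffding's inequality bounds the error.
\end{proof}

\begin{lemma}\label{lem:product}
Let $\ell=\lfloor(L-6)/4\rfloor$. The product of any $\ell$ permutations of $[Q-2]$ can be computed in $R(n)+O(1)$ rounds with error probability at most $Q^{-3}$.
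\end{lemma}
\begin{proof}
Extend the permutations to fix the points $u=Q-1$ and $u'=Q$, and let $\varrho$ be their product. For $x,y\in[Q-2]$, consider
\[
\omega_{x,y}=\big(\varrho\,(x\ u)\,\varrho^{-1}\,(y\ u')\big)^2=\big((\varrho(x)\ u)\,(y\ u')\big)^2 .
\]
If $\varrho(x)\ne y$, the two transpositions are disjoint and $\omega_{x,y}=\id$. If $\varrho(x)=y$, then $\omega_{x,y}$ is a $3$-cycle which depends only on $y$. Fix a permutation $g_y$ which conjugates this $3$-cycle to $\tau$.

Then $g_y\omega_{x,y}g_y^{-1}$ is $\tau$ if $\varrho(x)=y$, and is the identity otherwise. It is a product of $4\ell+6\le L$ permutations, each of which is an input, the inverse of an input, or fixed in advance. Pad with identities, and apply Lemma~\ref{lem:promise} to all pairs $(x,y)$ in parallel.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

Suppose $R(n)=o(\log\log n)$, and consider a 1-vs-2-cycle input on $t$ vertices. Number its $2t$ directed edges. Let $\pi$ send $(v,w)$ to $(w,v')$, where $v'\ne v$ is the other neighbor of $w$. This permutation is computed in $O(1)$ rounds by sorting. All of its cycles have length $t$ in the first case and length $t/2$ in the second. So $\pi^{t/2}=\id$ exactly when the input consists of two cycles.

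Let $Q=\Theta(t)$ be a multiple of $h$ with $Q\geq 2t+2$, and extend $\pi$ by fixed points. Write $t/2$ in base $B=\lfloor\ell/2\rfloor=\Theta(\log t)$. Horner's rule computes $\pi^{t/2}$ in $O(\log t/\log\log t)$ steps of the form $\varrho\leftarrow\varrho^B\pi^j$ with $j<B$. Each step is a product of at most $\ell$ permutations, so Lemma~\ref{lem:product} applies. The total number of rounds is
\[
O\Big(\frac{\log t}{\log\log t}\Big)\cdot\big(R(n)+O(1)\big)=o(\log t).
\]
The local space is $O(t^{\sigma'})$, the total space is polynomial, and the error probability is $O(t^{-2})$. This contradicts Conjecture~\ref{conj}. \qed

\appendix

\section{Algorithmic Preliminaries}

\subsection{For Reducing the Degree}\label{app:degree}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
Let $p_i=\Pr_C[i\in C]/k$, so that $\sum_ip_i=1$. Make $n_i=\lfloor np_i\rfloor+1$ copies of variable $i$, which is between $n$ and $2n$ copies in total. Draw $m_0=n\lceil2\eps^{-2}\ln q\rceil$ constraints independently by weight, and apply each to independent uniform copies of its variables. Let $D=\lceil k^2m_0/(\eps^2n)\rceil$, and delete every constraint containing a copy of degree greater than $D$. Sampling by weight amounts to sorting random thresholds together with the prefix sums of the weights. So all of this takes $O(1)$ rounds and linear space.

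For a fixed $x'$, a sampled constraint has expected payoff $\Ex\,\val_I(\dec(x'))$. By Hoeffding's inequality and a union bound, the average payoff before deletion is within $\eps$ of this for all $x'$, except with probability $2q^{2n}e^{-2\eps^2m_0}\le\eps$.

A given copy of $i$ occurs in a sampled constraint with probability $kp_i/n_i\le k/n$. By Markov's inequality, a given constraint is deleted with probability at most $k\cdot km_0/(nD)\le\eps^2$. So with probability at least $1-\eps$, at most an $\eps$ fraction is deleted, which changes every average by at most $\eps$. For the last assertion, give all copies of each variable its value in an optimal assignment of $I$.
\end{proof}

\subsection{For Repairing an SDP Solution}\label{app:robust}

\begin{proof}[Proof of Lemma~\ref{lem:robust}]
Ignore variables which occur in no constraint. Let $\tau=(kq)^2\kappa$, and let $\tilde X$ be the Gram matrix of $w_0$ and the $w_{i,S}$ with $S\ne0$.

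For each $C$, start from the mixture of $\mu_C$ with weight $1-\tau$ and the uniform distribution with weight $\tau$. For $i\ne j$ in $C$ and $S,S'\ne0$, reset the Fourier coefficients $\Ex\chi_S(x_i)$ and $\Ex\chi_S(x_i)\chi_{S'}(x_j)$ to
\[
(1-\tau)\ip{w_0}{w_{i,S}}\qquad\text{and}\qquad(1-\tau)\ip{w_{i,S}}{w_{j,S'}},
\]
respectively, and call the result $\nu_C$. At most $(kq)^2$ coefficients change, each by at most $\kappa$. So each probability changes by at most $\tau q^{-k}$, and $\nu_C\ge(1-\tau)\mu_C$ pointwise. Its total mass is still $1$. Thus $\nu_C$ is a distribution with $\Ex_{\nu_C}f_C\ge\Ex_{\mu_C}f_C-\tau$, and its marginal on $i$ does not depend on $C$.

Define $X$ to equal $(1-\tau)\tilde X$, with two exceptions. Its diagonal entries are $1$. For distinct $S,S'\ne0$, its entry at $((i,S),(i,S'))$ is $(1-\tau)\ip{w_0}{w_{i,S+S'}}$. Identifying each $(i,0)$ with the index $0$, we have $X[C]=\Mom(\nu_C)$ for every $C$.

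Moreover, $X=(1-\tau)\tilde X+\tau I+E$, where $E$ is block diagonal with blocks of size at most $q$. The entries of $E$ are at most $2\kappa$ in absolute value. Indeed, each diagonal entry of $\tilde X$ is within $\kappa$ of $1$, and both $\ip{w_{i,S}}{w_{i,S'}}$ and $\ip{w_0}{w_{i,S+S'}}$ are within $\kappa$ of $\Ex_{\mu_C}\chi_{S+S'}(x_i)$ for any $C\ni i$. So $E$ has operator norm at most $2q\kappa\le\tau$, and $X\succeq0$.

Let $w'_0$ and $w'_{i,S}$ be vectors with Gram matrix $X$, with $w'_{i,0}=w'_0$. The indicator of $x_i=a$ equals $q^{-1}\sum_S\chi_S(a)\chi_S(x_i)$. Hence $b_0=w'_0$ and $b_{i,a}=q^{-1}\sum_S\chi_S(a)w'_{i,S}$, together with the $\nu_C$, satisfy Definition~\ref{def:relax}.
\end{proof}

\end{document}
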